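\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Sol}{Sol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\begin{document}
\title[A quasipolynomial diameter bound]{A quasipolynomial diameter bound for finite simple groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write $\diam(G)$ for the largest diameter among the connected Cayley graphs of a finite group $G$. Babai's conjecture predicts that $\diam(G)$ is polynomial in $\log|G|$ when $G$ is non-abelian and simple. For classical groups of rank $n$ over a fixed field $\F_q$, the best published bound is $q^{O(n(\log n)^2)}$. We prove that $\diam(G)\le\exp(O((\log\log|G|)^{100}))$ for every non-abelian finite simple group, uniformly in the rank and in the field. As an application, every group of linear transformations of a finite vector space $V$ has diameter at most $|V|^{1+o(1)}$.
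\end{abstract}
\maketitle

\section{Introduction}

Let $S$ generate a finite group $G$. The diameter of the corresponding Cayley graph is the least $\ell$ such that every element of $G$ is a word of length at most $\ell$ in $S\cup S^{-1}$. We write $\diam(G)$ for its largest value over all choices of $S$.

Babai's conjecture \cite{BS} asserts that $\diam(G)\le(\log|G|)^{O(1)}$ for non-abelian finite simple groups. Helfgott \cite{He} proved it for $\mathrm{PSL}(2,p)$, and Pyber and Szab\'o \cite{PS} and Breuillard, Green and Tao \cite{BGT} proved it for groups of Lie type of bounded rank. For alternating groups, Helfgott and Seress \cite{HS} obtained the quasipolynomial bound $\exp((\log\log|G|)^{O(1)})$.

Much less has been available for groups of Lie type of large rank $n$ over $\F_q$. Biswas and Yang \cite{BY} gave the bound $q^{O(n(\log n+\log q)^3)}$, which Halasi, Mar\'oti, Pyber and Qiao \cite{HMPQ} improved to $q^{O(n(\log n)^2)}$. This is the best published bound valid over all fields (see \cite{EMST}). For untwisted classical groups over suitably large fields, Bajpai, Dona and Helfgott \cite{BDH} proved a bound of the form $(\log|G|)^{n^{O(1)}}$. Stronger results are known for random generators \cite{EJ} and for generating sets containing a transvection \cite{Ha,GHS,Eb}.

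Our main result is a quasipolynomial bound for all finite simple groups and all generating sets.

\begin{theorem}\label{main}
If $G$ is a non-abelian finite simple group, then
\[
\diam(G)\le\exp\big(O((\log\log|G|)^{100})\big),
\]
with an absolute implied constant.
\end{theorem}

For example, the bound for $\mathrm{SL}(n,2)$ drops from $\exp(O(n(\log n)^2))$ to $\exp(O((\log n)^{100}))$. The exponent $100$ has not been optimized. Babai's conjecture corresponds to the exponent $1$, which our method does not reach. The proof uses the classification of finite simple groups and \cite{HS}, but no product theorem for groups of Lie type.

The arguments of \cite{BY,HMPQ} begin by moving prescribed vectors to prescribed vectors, at a cost of $q^n$ steps. We use Euclidean geometry instead. If a ball in the Cayley graph grows slowly, then it acts approximately, and faithfully, by isometries on a Euclidean space of small dimension. A volume count shows that if an element has linear part $\sigma$ and $|\det(1-\sigma)|$ is small, then its centralizer is large. By induction this centralizer is close to being solvable, so it contains an element with a much smaller determinant. Iterating gives a contradiction.

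The first step of this plan is close to the proofs of Gromov's theorem on polynomial growth by Kleiner \cite{Kl}, Shalom and Tao \cite{ST} and Ozawa \cite{Oz}. Other borrowed ideas are credited where they occur.

It is shown in \cite{HMPQ} that every subgroup of $\GL(V)$, where $V=\F_q^n$, has diameter at most $|V|^{O((\log n)^2)}$. Combining Theorem \ref{main} with a theorem of Eberhard, Maini, Sabatini and Tracey \cite{EMST} gives the optimal exponent.

\begin{theorem}\label{linear}
Let $G$ be a finite group of order at least $16$ whose elements have order at most $e$. Then $\diam(G)\le e\cdot\exp(O((\log\log|G|)^{100}))$. In particular, if $V$ is a finite vector space and $G\le\GL(V)$, then $\diam(G)\le|V|^{1+o(1)}$ as $|V|\to\infty$.
\end{theorem}

A Singer cycle has diameter $\lfloor(|V|-1)/2\rfloor$, so the exponent $1$ cannot be lowered.

\section{Proof of Theorem \ref{main}}

\subsection{Three propositions}

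We state three propositions and deduce Theorem \ref{main} from them. Their proofs are postponed.

Logarithms are natural. Fix a sufficiently large integer $d$ and put
\[
\lambda=\log d,\qquad D=\exp(\lambda^7),\qquad Q=\lceil\exp(\lambda^{97})\rceil .
\]
Until Section \ref{sec:linear}, the finite groups under consideration have order at most $2^d$. Implied constants are absolute, and $o(1)$ refers to $d\to\infty$. A set $X$ is \emph{symmetric} if $1\in X=X^{-1}$, and $X^\ell$ is the set of products of at most $\ell$ of its elements. We write $g^x=x^{-1}gx$ and $[g,x]=g^{-1}g^x$. The solvable radical of $C$ is $\Sol(C)$.

Call a simple group \emph{small} if it is cyclic, alternating, or of order at most $\exp(\lambda^3)$. Call a group \emph{tame} if all its composition factors are small. We quote the following results.

\begin{fact}\label{facts}
\begin{enumerate}[(a)]
\item A transitive group of degree at most $d$ has diameter at most $\exp(\lambda^5)$ \cite{HS}. Hence so does every non-abelian small simple group.
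\item A composition factor of Lie type of a finite subgroup of $\GL(d,\C)$ has order $\exp(O(\lambda^2))$ \cite{FT,LaS}. Hence finite subgroups of $\GL(d,\C)$ are tame, and so are all subgroups of tame groups.
\item If $T$ is non-abelian simple, then $|\mathrm{Out}(T)|=O(d)$. Every element of $T$ is a product of $O(d)$ conjugates of any given non-identity element \cite{LSh}.
\item A simple group $T$ which is not small is of Lie type, and has a faithful representation of dimension at most $d^2$ over a finite field. If $x,a\in T\setminus\{1\}$, then $x^z$ commutes with $a$ for at most $2/3$ of all $z\in T$.
\item A solvable group has derived length $O(\lambda)$ \cite{Gl}. A group of order $n$ has an abelian subgroup of order at least $\exp(c\sqrt{\log n})$, where $c>0$ is absolute \cite{Py}.
\end{enumerate}
\end{fact}

The last assertion of (d) follows from the bound $4/(3q)$ of Liebeck and Saxl \cite{LSa} for fixed point ratios. Their only exceptions of large order are the groups $\mathrm{PSL}(2,q)$, where $|C_T(a)|\le q+1$ and $|x^T|\ge q(q-1)/2$.

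We also use three standard observations, due in essence to Milnor, Schreier and F\o lner.

\begin{lemma}\label{basic}
Let $X$ be a symmetric generating set of $C$.
\begin{enumerate}[(i)]
\item The normal closure of a subset of $C$ is generated by its conjugates under $X^d$. In particular, $C'$ is generated by conjugates of commutators which are words of length at most $3d$ in $X$.
\item If $X^k$ meets every coset of $H\le C$, for instance if $|C:H|\le k$, then $H\cap X^{2k+1}$ generates $H$.
\item For $\ell\ge1$ there is a non-empty set $F\subseteq X^\ell$ such that $|xF\triangle F|$ and $|Fx\triangle F|$ are $O(d/\ell)|F|$ for all $x\in X$. We call $F$ a \emph{F\o lner set in $X^\ell$}.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), a strictly increasing chain of subgroups has length at most $d$. Part (ii) is Schreier's lemma. For (iii), take $F=X^k$ with $k<\ell$ and $|X^{k+1}|/|X^k|$ minimal.
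\end{proof}

The main new ingredient is the following. It is proved in Sections \ref{sec:centralizer} and \ref{sec:tame}.

\begin{proposition}\label{propA}
Let $S$ be a symmetric generating set of a non-abelian simple group $G$. If $\langle C_G(g)\cap S^Q\rangle$ is tame for every $1\ne g\in S^Q$, then $S^Q=G$.
\end{proposition}

The next two propositions serve to verify its hypothesis. They are proved in Sections \ref{sec:classes} and \ref{sec:filling} respectively.

\begin{proposition}\label{propB}
Let $S$ be a symmetric generating set of a simple group $G$ which is not small. Let $\ell\ge Q^2$ be an integer with $S^{\ell Q}\ne G$.
\begin{enumerate}[(i)]
\item Every subgroup contained in $S^\ell$ is tame.
\item Every $1\ne g\in S^{\ell/Q}$ has at least $|S^{\ell/Q}|^{1/\lambda^2}$ conjugates under $S^\ell$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{propC}
Let $X$ be symmetric, $C=\langle X\rangle$ and $L\ge1$. Suppose that for every symmetric $Y\subseteq X^D$, the set $Y^L$ maps onto every non-abelian simple quotient of $\langle Y\rangle$.
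\begin{enumerate}[(i)]
\item The image of $X^{LD}$ in $C/\Sol(C)$ contains the socle.
\item If $C$ is not tame, then $X^{LD^2}$ contains a subgroup which is not tame.
\end{enumerate}
\end{proposition}

\subsection{The induction}

Let $\mathrm P(h,L)$ be the statement that $|S^L|\ge\min(|G|,e^h)$ for every symmetric generating set $S$ of every non-abelian simple group $G$ of order at most $2^d$. Clearly $\mathrm P(1,1)$ holds. We show that
\[
\mathrm P(h,L)\ \Longrightarrow\ \mathrm P\big((1+\lambda^{-2})h,\ LQ^3\big).
\]

Assume $\mathrm P(h,L)$, let $(G,S)$ violate the conclusion, and put $\ell=LQ^2$. By Fact \ref{facts}(a), $G$ is not small. Also $|S^{\ell/Q}|\ge e^h$. Let $1\ne g\in S^Q$. Proposition \ref{propB}(ii) gives
\[
|C_G(g)\cap S^\ell|\le|S^{2\ell}|\,e^{-h/\lambda^2}<e^h .
\]
Put $X=C_G(g)\cap S^Q$. For every symmetric $Y\subseteq X^D$ we now have $|Y^L|<e^h$. By $\mathrm P(h,L)$, the hypothesis of Proposition \ref{propC} holds. Since $X^{LD^2}\subseteq S^\ell$, Propositions \ref{propC}(ii) and \ref{propB}(i) show that $\langle X\rangle$ is tame. Proposition \ref{propA} then gives $S^Q=G$, a contradiction.

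After at most $2\lambda^3$ steps we have $h\ge d$. Therefore $\diam(G)\le Q^{6\lambda^3}=\exp(O(\lambda^{100}))$. This proves Theorem \ref{main}, assuming the three propositions.

\subsection{Proof of Proposition \ref{propC}}\label{sec:filling}

For (i) we may assume that $\Sol(C)=1$. Let $T=T_1,\dots,T_k$ be the simple factors of the socle, so $k\le d$. It suffices to show that $T\subseteq X^{L\exp(O(\lambda^5))}$.

We use a commutator argument of the kind found in \cite{BS}. Suppose that $T\le H\le T\times C_C(T)$ and that $H$ is generated by a subset of $X^\ell$. Suppose that each of at most $d$ normal subgroups of $H$ contains an element of $X^\ell$ not centralizing $T$. Then their intersection contains such an element of $X^{d^{O(1)}\ell}$. Indeed, given two such elements, Lemma \ref{basic}(i) provides a conjugate of the second under $X^{d\ell}\cap H$ whose commutator with the first does not centralize $T$. Now combine the subgroups along a binary tree.

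First take $H=T\times C_C(T)$. It has index $O(d^2)$, so it is generated within $X^{O(d^2)}$. The kernel of its action on any one orbit on $\{T_1,\dots,T_k\}$ contains $T$. By Fact \ref{facts}(a) and Lemma \ref{basic}(ii), this kernel is generated within $X^{\exp(O(\lambda^5))}$. We obtain an element of $H$ of length $\exp(O(\lambda^5))$ which normalizes every $T_i$ and does not centralize $T$. Its normal closure $H_1$ in $H$ contains $T$ and is generated within $X^{\exp(O(\lambda^5))}$.

For $i>1$, the group $H_1$ either centralizes or contains $T_i$. In the latter case $T_i\times C_{H_1}(T_i)$ has index $O(d)$ in $H_1$. By the hypothesis and Lemma \ref{basic}(ii), in both cases $C_{H_1}(T_i)$ is generated within $X^{L\exp(O(\lambda^5))}$. These centralizers contain $T$ and are normal in $H_1$, and their intersection is $T$. The commutator argument for $H_1$ therefore yields a non-identity element of $T$ of length $L\exp(O(\lambda^5))$. The hypothesis, applied to the quotient $T$ of $H$, gives the same bound for all its $T$-conjugates. Fact \ref{facts}(c) completes the proof of (i).

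For (ii), the quotient of $C/\Sol(C)$ by its socle is tame, by Fact \ref{facts}(b),(c). So some factor $T$ of the socle is not small. Lift its elements to $X^{LD}$, and let $N$ be the last term of the derived series of the group generated by the lifts. Then $N$ is perfect and $N/\Sol(N)\cong T$. By Lemma \ref{basic}(i) and Fact \ref{facts}(c),(e), $N$ has a symmetric generating set inside $X^{LD\exp(O(\lambda^2))}$ which maps onto $T$. Every non-trivial quotient of $N$ involves $T$, so by Fact \ref{facts}(b) the group $N$ has no non-trivial real representation of dimension at most $d$. Applying the next claim $O(\lambda)$ times, along the derived series of $\Sol(N)$, gives $N\subseteq X^{LD^2}$.

\begin{claim}
Let $N$ be a perfect group with no non-trivial real representation of dimension at most $d$, and let $A$ be an abelian normal subgroup. If a symmetric generating set $Y$ maps onto $N/A$, then $Y^{d^{O(1)}}=N$.
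\end{claim}

\begin{proof}
Let $W$ be the set of all conjugates of elements of $Y^3\cap A$. Then $W\subseteq Y^5$, and $W$ generates $A$. Consider the characters $\chi:A\to\R/\Z$ whose values on $W$ are within $1/(4d)$ of $0$. Lift them to vectors in $[-1/(4d),1/(4d)]^W$. If $d+1$ lifts were linearly independent, their subset sums would give $2^{d+1}$ distinct characters. So the lifts span a representation of $N$ of dimension at most $d$, and each such $\chi$ is $N$-invariant.

Choose a section $N/A\to Y$ and compose its $2$-cocycle with $\chi$. The values are so small that they lift to a real cocycle, which is a coboundary because $N/A$ is finite. Hence $\chi$ extends to a homomorphism $N\to\R/\Z$, and so $\chi=0$.

Let $W_0\subseteq W$ be maximal subject to having distinct subset products. Then $|W_0|\le d$, and each element of $W$ is a product of elements of $W_0$ with exponents $0,\pm1$. Thus every non-zero character is at distance at least $1/(4d^2)$ from $0$ somewhere on $W_0$. The lazy random walk on $A$ with steps $W_0^{\pm1}$ therefore has spectral gap $d^{-O(1)}$, and it reaches every element in $d^{O(1)}$ steps.
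\end{proof}

\section{A structure theorem for slowly growing balls}

\subsection{Flat orbits}

Let $G$ act orthogonally on a finite-dimensional Euclidean space $\HH$. We write $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and Hilbert--Schmidt norms. For a subspace $E$ with orthogonal projection $P_E$, and for $y\in\HH$, put
\[
\kappa_E(g)=\|gP_E-P_Eg\|,\qquad B_y(r)=\{g\in G:|gy-y|\le r\}.
\]
We have $\kappa_E(gh)\le\kappa_E(g)+\kappa_E(h)$, and $g$ is within $O(\kappa_E(g))$ of an orthogonal map preserving $E$. We say that $(y,E)$ is \emph{$\delta$-flat at scale $r$} if
\[
\kappa_E(g)\le\delta\quad\text{and}\quad\dist(gy-y,E)\le\delta r\qquad\text{for all }g\in B_y(r).
\]
In that case, if $p\in y+E$ and both $p$ and $gp$ are within $r/2$ of $y$, then $gp$ is within $2\delta r$ of $y+E$.

For $z\in\HH$ and $0<t\le d^{-20}$ we shall use the $G$-invariant function
\[
\phi_z(p)=t\log\sum_{g\in G}e^{-|gz-p|^2/2t}.
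\]
If $g$ is chosen at random with probability proportional to its summand, then
\begin{equation}\label{gibbs}
\begin{gathered}
\nabla\phi_z(p)=\Ex(gz)-p,\qquad\nabla^2\phi_z(p)=\Cov(gz)/t-I,\\
\Ex|gz-p|^2\le|z-p|^2+2td .
\end{gathered}
\end{equation}
The inequality holds because the entropy of $g$ is at most $d$. If $|z-p|\le1/6$, the event $|gz-p|>1/4$ contributes less than $e^{-d^2}$ to this second moment. This is absorbed by every error term below.

\begin{theorem}\label{flat}
Let $A$ be a symmetric generating set of a non-abelian simple group $G$. Let $\exp(-\lambda^{50})\le\delta\le d^{-100}$, and let $M$ be an integer with $\log M\ge\lambda\log^2(1/\delta)$ and $A^M\ne G$. Put $\Delta=1+\log|A^M|/\log M$. Then there are $\HH$, $y$ and $E$ such that
\begin{enumerate}[(i)]
\item $(y,E)$ is $\delta$-flat at scale $1$, $A\subseteq B_y(d^{-20})$ and $B_y(1)\subseteq A^M$;
\item $\dim E=O(\Delta\log(1/\delta))$, and in particular $\dim E\le d$;
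\item $\|(g-1)P_E\|\ge d^{-20}$ for every $1\ne g\in B_y(d^{-20})$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (i) and (ii)]
Let $\HH$ be the real regular representation and put $\Lambda=d^{50}$. Let $v$ be the indicator function of a F\o lner set in $A^{M/2}$, scaled to have norm $M^{1/3}$. Then $|av-v|^2\le1/\Lambda$ for $a\in A$. Choose $y$ to maximize
\[
\log\sum_{g\in G}e^{-|gy-y|^2}-\log\sum_{a\in A}e^{\Lambda|ay-y|^2}-M^{-1/2}|y-v|^2 ,
\]
and put $b(g)=gy-y$. Comparison with the value at $v$ gives $|b(a)|^2\le2d/\Lambda$ for $a\in A$, and $|y-v|^2\le2dM^{1/2}$. If $|b(g)|\le M^{1/3}/2$, then $gv$ and $v$ are not orthogonal, so $g\in A^M$.

Let $\nu$ on $G$ and $\nu'$ on $A$ be the symmetric probability measures proportional to the summands of the two sums. Put $\mu=(\nu+\Lambda\nu')/(1+\Lambda)$. The vanishing of the gradient at $y$ reads
\[
4(1+\Lambda)\Ex_\mu b=2M^{-1/2}(y-v),
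\]
so $|\Ex_\mu b|\le M^{-1/5}$. Since $\nu(|b|^2>u)\le e^{d-u}$, we also have $\Ex_\mu|b|^4=O(d^2)$.

Let $x_n=s_1\cdots s_n$ be the $\mu$-random walk, for $n\le M^{1/20}$. Then $b(x_n)=\sum_jx_{j-1}b(s_j)$ differs from a martingale by at most $nM^{-1/5}$. The errors caused by this drift are smaller than any fixed power of $\delta$, and we suppress them. We have $\Ex|b(x_n)|^4=O(n^2d^2)$ and $\Ex\,b(x_n)b(x_n)^{\mathsf T}=nF_n$, where
\[
F_1=\Ex_\mu bb^{\mathsf T},\qquad F_n=\frac1n\sum_{j=0}^{n-1}\Ex\,x_jF_1x_j^{-1}.
\]
These positive semidefinite operators have trace $O(d)$. Telescoping shows that $\|F_n-\Ex\,x_aF_nx_a^{-1}\|_2=O(ad/n)$. Expanding the square gives
\begin{equation}\label{almostinv}
\Ex\|x_aF_nx_a^{-1}-F_n\|_2^2=O(ad^2/n).
\end{equation}

By Markov's inequality, $x_n\in A^M$ with probability at least $1-1/d$. Hence its entropy satisfies $\mathrm H(x_n)\le\log|A^M|+2$. The increments $h_n=\mathrm H(x_{n+1})-\mathrm H(x_n)$ are non-increasing. So $nh_n=O(\Delta)$ for at least half of the powers of two $n\le M^{1/20}/2$. Call these times good, and put $\omega=\delta^3$.

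We claim that if $n$ is good, $1\le a\le\omega^{10}n$, $\alpha\ge\omega$, and $\Pi$ is an orthogonal projection, then
\begin{equation}\label{ozawa}
\|\Pi F_n\Pi\|\le\alpha\quad\Longrightarrow\quad\tr(\Pi F_a)=O(\Delta\alpha).
\end{equation}
This is a trace form of the entropy argument of \cite{BDKY,Oz}. Let $s$ and $x$ be independent and distributed as $x_a$ and $x_n$. Let $\pi$ be the law of $(s,sx)$ and $\pi'$ the product of its marginals. Their relative entropy is $\mathrm H(x_{a+n})-\mathrm H(x_n)=O(a\Delta/n)$, and it bounds $\sum(\sqrt\pi-\sqrt{\pi'})^2$. By Cauchy--Schwarz, every function $f$ satisfies
\[
(\Ex_\pi f-\Ex_{\pi'}f)^2=O(a\Delta/n)\,(\Ex_\pi f^2+\Ex_{\pi'}f^2).
\]
Take $f(s,z)=\langle\Pi b(s),b(z)\rangle$ and put $u=\tr(\Pi F_a)$. Then $\Ex_\pi f=au$, $\Ex_{\pi'}f=0$ and $\Ex_{\pi'}f^2\le au(n\alpha+O(ad))$. Using $b(sx)=b(s)+sb(x)$ and \eqref{almostinv}, we get
\[
\Ex_\pi f^2\le2\Ex|b(s)|^4+2n\Ex\langle sF_ns^{-1}\Pi b(s),\Pi b(s)\rangle=O\big(an(\alpha u+d^2\omega^5)\big).
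\]
Hence $u^2=O(\Delta\alpha u+\Delta d^2\omega^5)$, which proves \eqref{ozawa}.

Choose $k=O(\log(1/\delta))$ with $2^k\omega\ge\tr F_1$. By the hypothesis on $M$ there are good times $n_0,\dots,n_k$ such that $n_0$ and all ratios $n_i/n_{i-1}$ are at least $\omega^{-10}$. Let $m_i$ be the number of eigenvalues of $F_{n_i}$ exceeding $2^i\omega$. Then $m_k=0$, and \eqref{ozawa} with eigenvalue interlacing gives $m_{i-1}\le m_i+O(\Delta)$. So $m_0=O(k\Delta)$, which is less than $d$.

The spectrum of $F_{n_0}$ has a gap of length $\omega/d$ inside $[\omega,2\omega]$. Let $E$ be the sum of the eigenspaces above this gap. By \eqref{almostinv} and \eqref{ozawa} with $a=1$,
\[
\Ex_\mu\kappa_E(s)^2=O(d^4\omega^8),\qquad\Ex_\mu\dist(b(s),E)^2=O(d\omega).
\]
Since $\nu\le(1+\Lambda)\mu$, there is a set $\Omega$ with $\nu(\Omega)\ge0.9$ on which $\kappa_E\le\delta/d^2$, $\dist(b,E)\le\delta/d^2$ and $|b|\le2\sqrt d$. If $g\in B_y(1/d)$, then $\nu(gs)\ge\nu(s)/2$ for $s\in\Omega$. So some $s\in\Omega$ has $gs\in\Omega$. From $g=(gs)s^{-1}$ and $b(g)=b(gs)-gb(s)$ we see that $(y,E)$ is $\delta$-flat at scale $1/d$. Replacing $y$ by $dy$ gives (i) and (ii).
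\end{proof}

\begin{proof}[Proof of (iii)]
We shrink commutators, as in the classical proofs of the theorems of Jordan and Bieberbach, and move the base point at each step to remove the error. Suppose that $g$ violates (iii). Let $e_1,\dots,e_m$ be an orthonormal basis of $E$. Put
\[
z_0=(y,e_1,\dots,e_m)\in\HH^{m+1},\qquad\hat E=E^{m+1}.
\]
Then $(z_0,\hat E)$ is $d\delta$-flat at scale $1$. The conjugates of $g$ under $A^d$ generate $G$ and lie in $B_{z_0}(d^{-18})$. We construct points $z_k$, for $k\le d$, such that
\[
|z_k-z_0|\le kd^{-9},\qquad\dist(z_k,z_0+\hat E)\le kd^2\delta,\qquad\langle B_{z_k}(2^{-k}d^{-18})\rangle=G .
\]

Given $z=z_k$, put $\beta=2^{-k}d^{-18}$ and $t=d^{-20}$. The map $\Psi(p)=p+\nabla\phi_z(p)$ commutes with $G$. Set $z_{k+1}=\Psi(z)$. The first two conditions follow from \eqref{gibbs} and flatness. For the same reasons, within distance $\sqrt t$ of $z$ the derivative of $\Psi$ has norm $O(d)$, and its restriction to $\hat E^\perp$ has norm at most $d^{-50}$.

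Each $x\in B_z(\beta)$ moves $z_0$ by at most $3d^{-8}$, so $\|P_{\hat E}(x-1)\|\le3d^{-8}$. By Lemma \ref{basic}(i), $G=G'$ is generated by words $w$ of length at most $3d$ in $B_z(\beta)$ in which every letter has exponent sum zero. Expand $wz-z$ as a sum of terms $\pm w'(xz-z)$, with $w'$ a prefix of $w$. The signs cancel letter by letter, so
\[
|wz-z|\le3d\beta,\qquad|P_{\hat E}(wz-z)|=O(d^{-6}\beta).
\]
Therefore $|wz_{k+1}-z_{k+1}|=|\Psi(wz)-\Psi(z)|\le\beta/2$, as required.

Since $|G|\le2^d$, every element of $G$ moves $z_d$ by at most $d^{-18}$. Thus $G=B_y(1)\subseteq A^M$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{propB}}\label{sec:classes}

Put $R=\exp(\lambda^2)$ and apply Theorem \ref{flat} with $A=S^\ell$, $\delta=1/R$ and $M=Q$.

Let $H\subseteq S^\ell$ be a subgroup. The average of the $H$-conjugates of $P_E$ is within $\delta$ of $P_E$. So it has a spectral projection within $O(\delta)$ of $P_E$. The range of this projection is $H$-invariant and has dimension at most $d$. By Theorem \ref{flat}(iii), $H$ acts faithfully on it. Fact \ref{facts}(b) gives (i).

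For (ii), put $N=\lfloor\lambda^2\rfloor$. We need two tools.

\emph{Sampling.} A random quadratic form of norm $O(1)$ on a space of dimension at most $d^2$ has $N$ values whose mean is within $o(1)$ of its expectation in operator norm. This follows from the matrix Chernoff bound of Ahlswede and Winter \cite{AW}.

\emph{Escape.} If $x,a_1,\dots,a_N\in G\setminus\{1\}$, then for some $z\in S^Q$ the element $x^z$ fails to commute with at least $N/3$ of the $a_i$. Indeed, by Fact \ref{facts}(d) there is such a $z$ in $G$. In a faithful representation of dimension at most $d^2$, this is witnessed by a non-zero product of at most $N$ entries of the matrices $x^za_i-a_ix^z$. As a function of $z$, that product is a matrix coefficient of a representation of dimension at most $d^{4N}$. The linear span of the image of $S^j$ in this representation stabilizes by $j=d^{8N}\le Q$. So the product is non-zero somewhere on $S^Q$.

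Let $\sigma(x)$ be the compression of $x$ to $E$, and write $\|x\|_*=\|\sigma(x)-1\|_2$. For $1\ne x\in S^\ell$ this lies between $d^{-21}$ and $2d$. Hence there is an integer $k$ with $2\ell/Q\le k\le\ell/R^4$ having the following property: if $\mu$ is the minimum of $\|x\|_*$ on $S^k\setminus\{1\}$, attained at $a$, then $\|x\|_*\ge\mu/2$ on $S^{kR^4}\setminus\{1\}$. The map $\sigma$ is multiplicative and orthogonal on $S^\ell$ up to $O(1/R)$. Below we suppress errors of size $d^{O(1)}R^{-1/2}$, which are $o(\mu^2)$.

Put $T(x)=(\sigma(x)-1)^{\mathsf T}(\sigma(x)-1)$. Let $B=\Ex\,T(a^u)$, where $u$ is uniform in a F\o lner set in $S^{kR^3}$. Up to the suppressed errors, $\tr B=\mu^2$ and $B^{1/2}$ commutes with $\sigma(S^{kR^2})$. Define $\|x\|_B=\|(\sigma(x)-1)B^{1/2}\|_2$. We first show, in the spirit of Bochert's argument for permutations, that
\begin{equation}\label{bochert}
\|x\|_B\ge\mu/15\qquad\text{for }1\ne x\in S^{kR^2}.
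\end{equation}
Choose $w\in S^d$ with $x'=[x,a^w]\ne1$. Then $\|x'\|_*\le2\mu$ and $\|x'\|_B\le2\|x\|_B$. Sample $u_1,\dots,u_N$ for $T(a^u)$, and apply escape to $x'$ and the $a^{u_i}$. Orthogonal matrices $U,V$ satisfy $\|UV-VU\|_2\le2\|(U-1)(V-1)\|_2$. Therefore
\[
\frac{\mu^2}{12}\le\frac1N\sum_i\|[x'^z,a^{u_i}]\|_*^2\le\frac4N\sum_i\tr\big(T(x'^z)T(a^{u_i})\big)\le4\|x'\|_B^2+o(\mu^2).
\]
This proves \eqref{bochert}.

Now let $1\ne g\in S^k$, and let $u$ be uniform in a F\o lner set in $S^{kR}$. Consider the quadratic form
\[
q_u(Z)=\|\sigma(g^u)Z-Z\sigma(g^u)\|_2^2
\]
on $\mathrm{End}(E)$. Its expectation is invariant under conjugation by $\sigma(S^k)$. Take a new sample $u_1,\dots,u_N$ for this form, with mean $\bar q$. For $x\in S^{3k}$ the matrix $Z_x=\sigma(x)B^{1/2}$ satisfies $\|Z_x\|_2=\mu$ and $q_u(Z_x)=\|[x,g^u]\|_B^2$.

Suppose that $1\ne x\in S^k$ commutes with every $g^{u_i}$. Then $\bar q(Z_x)=0$. Passing to the expectation and back gives $\bar q(Z_{x^z})=o(\mu^2)$ for all $z\in S^k$. This contradicts escape and \eqref{bochert}. It follows that $x\mapsto(g^{u_1x},\dots,g^{u_Nx})$ is injective on $S^{k/2}$, which proves (ii).

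\section{A lower bound for centralizers}\label{sec:centralizer}

\subsection{The volume count}

In this section and the next, put
\[
\varepsilon=\exp(-\lambda^{21}),\qquad K=\exp(\lambda^{23}),\qquad\delta=K^{-10}.
\]
For a subspace $F$ of $\HH$ or of its complexification, define
\[
\LL_F(g)=\tr\big(P_F\,\psi(g)\big),\qquad\psi(g)=-\tfrac12\log\big(\varepsilon^2+(g-1)^{\mathsf T}(g-1)\big).
\]
This is a regularized form of $-\log|\det(1-g)|$ on $F$. It is additive over orthogonal sums and is at most $\lambda^{21}\dim F$. By concavity of the logarithm,
\begin{equation}\label{jensen}
\|(g-1)P_F\|\le\beta\quad\Longrightarrow\quad\LL_F(g)\ge-\dim F\cdot\log(\varepsilon+\beta).
\end{equation}
Define $\tau\in(0,1)$ by $(1-\tau)^2=\tau\varepsilon^2$. For $|\theta|=1$ we have $\varepsilon^2+|1-\theta|^2=|1-\tau\theta|^2/\tau$, so
\begin{equation}\label{series}
\psi(g)=\tfrac12\log\tau+\sum_{k\ge1}\frac{\tau^k}{2k}(g^k+g^{-k}).
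\end{equation}
If $\dim F\le d$ and $\kappa_F(g)\le1/K$, then replacing $g$ by a nearby isometry preserving $F$ changes $\LL_F(g)$ by $o(1)$.

Call $(x,E)$ an \emph{$N$-chart} if $\dim E\le d$, the pair is $K^{-9}$-flat at scale $\sqrt K$, and there are $N$ orbits of $G$ such that every point of $x+E$ within $\sqrt K$ of $x$ is within $1$ of one of them. The next lemma is a local version of the computation of an orbital integral in the Selberg trace formula.

\begin{lemma}\label{count}
Let $(x,E)$ be an $N$-chart, $1\le\rho\le K^{1/3}$ and $g\in B_x(\rho)$. Then
\[
\log|C_G(g)\cap B_x(\rho/\varepsilon^2)|\ge\LL_E(g)-\log N-O(1).
\]
\end{lemma}

\begin{proof}
Put $m=\dim E$, $t=d^4\rho^2$ and $\rho_1=\sqrt{td}/\varepsilon$. For $u\in E$ let
\[
q(u)=(|(g-1)u|^2+\varepsilon^2|u|^2)/t .
\]
Then $\int_Ee^{-\pi q}=t^{m/2}e^{\LL_E(g)+o(1)}$. At least half of this integral comes from the region $q\le d$, where $|u|\le\rho_1$. So there are an orbit $Gz$ and a subset $\Omega$ of this region such that every point of $x+\Omega$ is within $1$ of $Gz$, and
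\begin{equation}\label{lower}
\int_\Omega e^{-\pi q}\ge t^{m/2}e^{\LL_E(g)}/(3N).
\end{equation}
We may choose $z$ with $|z-x|\le2\rho_1$. Define
\[
w(p)=e^{-|p-z|}\,\frac{\max_he^{-|hp-z|}}{\sum_he^{-|hp-z|}},\qquad I_h(a)=\int_{p\in x+E,\ |p-hz|\le a}w(h^{-1}p)\,dp .
\]
The function $\log w$ is $3$-Lipschitz, and $\sum_hw(h^{-1}p)=e^{-\dist(p,Gz)}\le1$.

Let $p=x+u$ with $u\in\Omega$. The elements $h$ with $|p-hz|>d$ contribute at most $2^de^{-d}$ to the last sum, so those with $|p-hz|\le d$ contribute at least $1/3$. Each of the latter lies in $B_x(4\rho_1)$, and the conjugate $f=g^h$ satisfies
\[
|fz-z|=|ghz-hz|\le|(g-1)u|+\rho+2d .
\]
Hence $|fz-z|^2/t\le q(u)+o(1)$. Summing over the $h$ which arise in this way,
\[
\int_\Omega e^{-\pi q}=O\Big(\sum_he^{-\pi|g^hz-z|^2/t}I_h(d)\Big).
\]

For such $h$ and $f$ we have $fh^{-1}\in B_x(\sqrt K)$. By flatness, on the ball of radius $\sqrt K$ about $x$ in $x+E$, this element agrees up to distance $1$ with an isometry of $x+E$. Thus $I_h(d)\le e^3I_f(d+1)$. On the domain of $I_f(d+1)$ we have $|p-z|^2/t=|fz-z|^2/t+o(1)$. Finally, each $f$ comes from at most $n=|C_G(g)\cap B_x(8\rho_1)|$ elements $h$. Therefore
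\[
\int_\Omega e^{-\pi q}=O(n)\int_{x+E}e^{-\pi|p-z|^2/t}\sum_fw(f^{-1}p)\,dp=O(nt^{m/2}).
\]
Compare this with \eqref{lower}, noting that $8\rho_1\le\rho/\varepsilon^2$.
\end{proof}

\subsection{Choosing the chart}

We cannot ensure that $N$ is bounded. However, a large $N$ produces many independent invariant functions, whose gradients are nearly fixed by elements of small displacement. This makes $\LL_E$ large enough to pay for the loss. The idea resembles the use of strainers in \cite{BGP}.

\begin{lemma}\label{strainer}
Let $(y,E)$ be $\delta$-flat at scale $r$, with $\dim E\le d$. There are a point $x\in y+E$ with $|x-y|\le r/20$, an integer $k\ge0$, and smooth $G$-invariant functions $f_1,\dots,f_k$ on $\HH$ such that
\begin{enumerate}[(i)]
\item the points of $y+E$ within $r/10$ of $y$ are covered by the $r/K$-neighbourhoods of at most $2K^{2k}$ orbits;
\item the vectors $\nabla f_i(x)$ are orthonormal and lie within $K^2\delta$ of $E$;
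\item $\|\nabla^2f_i\|\le K^5/r$ on the ball of radius $r$ about $y$ in $\HH$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $r=1$. Let $\mathcal N$ be a maximal set of points of $y+E$ within $1/10$ of $y$ whose orbits are more than $1/K$ apart. Consider $\phi_z$ for $z\in\mathcal N$, with $t=K^{-3}$.

Let $x=y+\gamma/(100d)$, where $\gamma$ is a standard Gaussian vector in $E$. Integration by parts and \eqref{gibbs} give
\[
\Ex_\gamma\tr(P_E\nabla^2\phi_z(x))=100d\,\Ex_\gamma\langle\nabla\phi_z(x),\gamma\rangle=O(d^2).
\]
So the non-negative quantity $\tr(P_E\Cov(gz))$ has mean $O(d^2t)$. Fix $x$ with $|x-y|\le1/20$ for which it is $O(d^2t)$ for at least half of the points $z$. By flatness, the variance of $gz$ perpendicular to $E$ is $O(\delta^2)$. For these $z$, put $\xi_z=\nabla\phi_z(x)$. The point $x+\xi_z=\Ex(gz)$ is within $1/(4K)$ of $Gz$. Hence the $\xi_z$ are $1/(2K)$-separated. They have norm at most $1$ and lie within $O(\delta)$ of $E$.

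Choose $k$, and $k$ of these vectors, to maximize $(8K)^k$ times the volume they span. Every $\xi_z$ is within $1/(8K)$ of their span, so a packing argument gives $|\mathcal N|/2\le(9K)^k$. This proves (i).

Each chosen vector is at distance at least $1/(8K)$ from the span of the others. So a unit vector in their span has coefficients at most $8K$. In particular $k\le d$, since any $d+1$ of them would have linearly independent projections to $E$. Express an orthonormal basis of their span in terms of them, and let the $f_i$ be the same combinations of the $\phi_z$. Then (ii) holds, and (iii) follows from \eqref{gibbs}.
\end{proof}

\begin{proposition}\label{chart}
Let $S$ be a symmetric generating set of a non-abelian simple group $G$, with $S^Q\ne G$. Then for some $\HH$ and $N$ there is an $N$-chart $(x,E)$ such that
\begin{enumerate}[(i)]
\item $B_x(\sqrt K)\subseteq S^Q$, and $\|(g-1)P_E\|\ge d^{-21}$ for all $1\ne g\in B_x(\sqrt K)$;
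\item some $1\ne g\in B_x(1)$ has $\LL_E(g)\ge\frac13\lambda^{21}(1+\log N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $J=\lceil2\lambda^{24}\rceil$, $r_i=\delta^{2i+1}$, $\delta_0=\delta^{2J+3}$ and $M=\lceil\exp(\lambda\log^2(1/\delta_0))\rceil$. Then $\log M=O(\lambda^{95})$. For some $1\le j\le2\lambda$, the set $A=S^{M^j}$ satisfies $|A^M|\le|A|^2$. As $A^M\subseteq S^Q\ne G$, we have $|A|\ge M$. Apply Theorem \ref{flat} with $\delta_0$, obtaining $(y_0,E_0)$. Its dimension bound shows that $m_0=\dim E_0$ satisfies
\begin{equation}\label{many}
|A|\ge\delta_0^{-10m_0}.
\end{equation}
Also $m_0\ge1$, by Theorem \ref{flat}(iii).

We define pairs $(y_i,E_i)$ for $i\le J$, with $y_i\in y_0+E_0$ and $E_i\le E_0$, which are $\delta$-flat at scale $r_i$. Given $(y_i,E_i)$, Lemma \ref{strainer} provides a point $y_{i+1}$ and $k_i$ functions, which we say belong to stage $i$. Let $E_{i+1}$ consist of the vectors in $E_0$ orthogonal to $\nabla f(y_{i+1})$ for all $f$ of stages $0,\dots,i$.

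We check flatness. Let $f$ belong to a stage $j<i$. On the ball of radius $r_i$ about $y_i$, its gradient differs from $\nabla f(y_{j+1})$ by $O(K^5\delta^2)$. Hence the gradients at $y_i$ from all earlier stages are orthonormal up to $O(K^2\delta)$ and lie within $O(K^2\delta)$ of $E_0$. Their projections form a nearly orthonormal basis of $E_0\cap E_i^\perp$. For $g\in B_{y_i}(r_i)$, the identities $g\nabla f(y_i)=\nabla f(gy_i)$ and $f(gy_i)=f(y_i)$ give
\begin{equation}\label{fixed}
|(g-1)\nabla f(y_i)|=O(K^5\delta^2),\qquad\langle\nabla f(y_i),gy_i-y_i\rangle=O(K^5\delta^2r_i).
\end{equation}
Such a $g$ lies in $B_{y_0}(2\delta)$, so $\kappa_{E_0}(g)\le\delta_0$ and $\dist(gy_i-y_i,E_0)\le2\delta_0\le2\delta^2r_i$. Together with \eqref{fixed}, this shows that $(y_i,E_i)$ is $\delta$-flat at scale $r_i$. It also shows that $g$ moves unit vectors of $E_0\cap E_i^\perp$ by at most $\delta$.

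Put $n_i=k_i+\dots+k_{J-1}\le d$. There is an $i<J$ with $k_i\le\lambda^{-23}n_i$, since otherwise
\[
1\le n_{J-1}\le(1-\lambda^{-23})^{J-1}d<1 .
\]
Fix this $i$, and put $x=y_{i+1}$, $E=E_i$ and $n=n_i$. When $r_i/K$ is taken as the unit of length, $(x,E)$ is an $N$-chart with $\log N\le1+2k_i\log K\le1+2n$. Part (i) follows from Theorem \ref{flat} and the previous paragraph.

We prove (ii) in the original units. The points $ay_J$, for $a\in A$, lie within $2\delta_0$ of the unit ball of $y_0+E_0$. By \eqref{many} and the pigeonhole principle there is a set $Y$ with $|Y|\ge\delta_0^{-9m_0}$ and $Y^{-1}Y\subseteq B_{y_J}(r_J)$. After a left translation we may assume that $1\in Y$. Elements of $Y^{-1}Y$ move $x$ by less than $r_i/K$.

Let $F$ be spanned by the projections to $E$ of the gradients at $y_J$ from stages $i,\dots,J-1$. These gradients lie within $O(dK^2\delta)$ of $E$. So $\dim F=n$, and \eqref{fixed} shows that $Y^{-1}Y$ moves unit vectors of $F$ by at most $K^{-7}$. By \eqref{jensen}, $\LL_F\ge n(\lambda^{21}-1)$ on $Y^{-1}Y$.

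The space $E'=E\cap F^\perp$ is non-zero by (i). For $a\in Y$ choose an orthogonal map $u_a$ of $E'$ within $O(K^{-7})$ of the restriction of $a$. As in Molien's formula,
\[
\Ex_{a,b\in Y}\det(1-\tau u_a^{-1}u_b)^{-1}=\sum_{k\ge0}\tau^k\big\|\Ex_{a\in Y}\mathrm{Sym}^k(u_a)\big\|_2^2\ge\frac1{1-\tau^2}\ge\frac1{2\varepsilon},
\]
because every even symmetric power has a vector fixed by the orthogonal group. The pairs with $a=b$ contribute at most $(1-\tau)^{-m_0}/|Y|\le1$. Hence some $g=a^{-1}b\ne1$ has $\LL_{E'}(g)\ge\lambda^{21}-O(1)$. Adding $\LL_F(g)$ gives (ii).
\end{proof}

\section{Tame subgroups}\label{sec:tame}

\subsection{Approximate eigenvectors of solvable groups}

We need an approximate version of the Lie--Kolchin--Mal'cev theorem. In this subsection we work in the complexification of $\HH$ and put $\eta=\exp(-\lambda^3)$.

\begin{lemma}\label{diag}
Suppose that a family of Hermitian contractions on a space of dimension at most $d$ has all commutators of norm $O(\eta)$. Then there is an orthogonal decomposition of the space such that each member is within $\eta^{1/4}$ of an operator which is scalar on each summand.
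\end{lemma}

\begin{proof}
As long as the compression of some member to some summand has a gap of length $\eta^{1/3}$ between consecutive eigenvalues, split the summand there. The off-diagonal blocks that this creates in any other member have norm $O(d\eta^{2/3})$. So the bound on commutators of compressions increases by only $O(d^2\eta^{4/3})$. There are at most $d$ splittings, and the bound remains $O(\eta)$. At the end each compression has spectrum of diameter at most $d\eta^{1/3}$.
\end{proof}

\begin{lemma}\label{LK}
Let $X$ be symmetric with $\langle X\rangle$ solvable. Let $\dim U\le d$ and $0<\beta\le D^{-2}$, and suppose that $\kappa_U\le\beta$ on $X$. For every unit vector $w\in U$ there are a unit vector $\xi\in U$ with $|\langle\xi,w\rangle|\ge1/D$ and a partition of $X$ into at most $D$ classes such that $\dist(x^{-1}x'\xi,\C\xi)\le D\beta$ whenever $x,x'$ are in the same class.
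\end{lemma}

\begin{proof}
Say that a pair $(X,U)$ has \emph{level $j$ and range $\ell$} if $\kappa_U\le\eta/\ell$ on $X$, and every $g\in\langle X\rangle^{(j)}\cap X^\ell$ satisfies $\|(g-\theta)P_U\|\le\eta$ for some scalar $\theta$. The given pair has level $O(\lambda)$ and range $\eta/\beta$.

From a pair of level $j\ge1$ and range $\ell\ge D$ we shall construct a pair $(X',U')$ of level $j-1$ and range $\ell\exp(-O(\lambda^4))$. Here $X'\subseteq X^2$ will be symmetric, $X$ will be covered by $\exp(O(\lambda^2))$ left translates of $X'$, and
\[
\dim U'\le\dim U,\qquad|P_{U'}w|\ge|P_Uw|/d-\eta^{1/20}.
\]

This suffices. Iteration gives a pair $(X_0,U_0)$ of level $0$ and range $\ell_0\ge\beta^{-1}\exp(-O(\lambda^5))$, with $|P_{U_0}w|\ge\exp(-O(\lambda^2))$. If the first $k$ powers of a unitary matrix are all within $1/10$ of scalars, then the matrix is within $O(1/k)$ of a scalar. So each element of $X_0$ is within $O(1/\ell_0)$ of a scalar on $U_0$. Let $\xi$ be the normalization of $P_UP_{U_0}w$, and partition $X$ using $\exp(O(\lambda^3))$ left translates of $X_0$. These have the required properties.

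We turn to the construction. Let $N=\langle X\rangle^{(j-1)}$ and $r=\dim U$. Write $\sigma$ for compression to $U$, and $|g|$ for length with respect to $X$.

\emph{Step 1: the approximate centre.}
For $g,h\in N\cap X^{\ell/4}$ we have
\[
\sigma(g)\sigma(h)=c(g,h)\sigma(h)\sigma(g)+O(\eta)
\]
for a scalar $c(g,h)$. Taking determinants, we may choose it to be an $r$-th root of unity, and then it is unique. So $c$ is alternating, bimultiplicative and invariant under conjugation, as long as all elements involved lie in $X^{\ell/4}$.

For $a\le\ell/(4d^2)$, let $\Gamma_a$ be the free abelian group on $N\cap X^a$ modulo the radical of the form induced by $c$. Then $|\Gamma_a|\le r^2$. Otherwise $r^2+1$ distinct classes would be represented by products of at most $r^2$ generators. For two such representatives $g,g'$, conjugation by some $\sigma(h)$ multiplies $\sigma(g)^*\sigma(g')$ by a non-trivial $r$-th root of unity, up to $O(\eta)$. Its trace is therefore $O(d^2\eta)$. We would get $r^2+1$ nearly orthogonal elements of $\mathrm{End}(U)$, which is impossible.

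If $a\le b$, then $\Gamma_a$ is a quotient of the subgroup of $\Gamma_b$ generated by $N\cap X^a$. So we can choose $a\ge\ell\eta^{O(\lambda)}$ such that $b=a/\eta\le\ell/(4d^2)$ and $|\Gamma_a|=|\Gamma_b|$. Then $\Gamma_b$ is generated by the classes of some $h_1,\dots,h_k\in N\cap X^a$, with $k=O(\lambda)$. Fix a representative in $N\cap X^{d^2a}$ of each class.

Let $Z$ be the set of $g\in N\cap X^b$ with trivial class, that is, with $c(g,h_i)=1$ for all $i$. If $g\in Z\cap X^{b/2}$ and $x\in X^{b/4}$, then $g^x\in Z$, since $c(g^x,h_i)=c(g,xh_ix^{-1})=1$.

\emph{Step 2: weight spaces.}
Apply Lemma \ref{diag} to the real and imaginary parts of the operators $\sigma(g)$, $g\in Z$. We get $U=\bigoplus U_i$, with $\sigma(g)$ acting on $U_i$ as a scalar $\theta_i(g)$ up to $O(\eta^{1/4})$. Put
\[
\Delta(i,i')=\max_{g\in Z}\big(|\theta_i(g)-\theta_{i'}(g)|-10|g|/b\big).
\]
The maximum is attained with $|g|\le b/4$. Let $\gamma=\eta^{1/8}$ and $\ell_1=\gamma^2b$. For $x\in X^{\ell_1}$, write $i\to p$ if the block of $\sigma(x)$ from $U_i$ to $U_p$ has norm at least $\gamma$. This implies $\theta_p(g)=\theta_i(g^x)+O(\gamma)$ for $g\in Z\cap X^{b/2}$. Hence $i\to p$ and $i'\to p'$ imply $\Delta(p,p')\le\Delta(i,i')+C_0\gamma$, for a sufficiently large constant $C_0$.

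Choose $\alpha$ with $C_0\gamma\le\alpha=O(d^2\gamma)$ such that $\Delta$ takes no value in $(\alpha,\alpha+C_0\gamma]$. Join $i$ and $i'$ when $\Delta(i,i')\le\alpha$. Call the sum of the $U_i$ over a connected component a \emph{cluster}. Up to errors $d^{O(1)}\gamma$, the following hold:
\begin{itemize}
\item $X^{\ell_1}$ permutes the clusters;
\item $N\cap X^{\ell_1}$ preserves each cluster, since it nearly commutes with $\sigma(Z)$;
\item $Z\cap X^{\ell_1}$ acts by scalars on each cluster.
\end{itemize}

\emph{Step 3: the new pair.}
Let $P$ be the projection to a cluster with $|Pw|\ge|P_Uw|/d$. Consider the tuple of operators $\Xi=(P,h_1P,\dots,h_kP)$, and conjugate it by some $x\in X^{\ell_1/4}$. Up to $d^{O(1)}\gamma$, the operator $xPx^{-1}$ is a cluster projection $P'$, and $xh_iPx^{-1}$ equals $\theta fP'$ for a scalar $\theta$ and one of the fixed representatives $f$. Given $P'$ and $f$, comparing determinants leaves at most $d$ possibilities for $\theta$, up to the same kind of error. So these conjugates of $\Xi$ lie in $n=\exp(O(\lambda^2))$ sets of diameter at most $\gamma'=d^{O(1)}\gamma$.

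Let $X'$ consist of the elements of $X^2$ which move $\Xi$ by at most $\gamma'$. Then $n$ left translates of $X'$ cover $X$. A word in $X'$ of length at most $\ell_1/8$ moves $\Xi$ through the union of the $n$ sets in steps of size at most $\gamma'$. So it moves $\Xi$ by at most $2n\gamma'\le\eta^{1/10}$ in total. If such a word $g$ lies in $N$, it follows that $c(g,h_i)=1$ for all $i$. Thus $g\in Z$, and $g$ is within $d^{O(1)}\gamma$ of a scalar on the range of $P$.

Average the conjugates of $P$ over a F\o lner set in $(X')^{\ell_1/8}$. Let $U'$ be the spectral subspace of the average for the eigenvalues above $1/2$. Then $\|P_{U'}-P\|=O(\eta^{1/10})$, and $\kappa_{U'}=O(d/\ell_1)$ on $X'$. Put $\ell'=\eta^6\ell_1$. An element of $N\cap(X')^{\ell'}$ acts on $U'$, up to $O(d\eta^6)$, as a unitary matrix whose first $\eta^{-2}$ powers are within $o(1)$ of scalars. It is therefore within $\eta$ of a scalar on $U'$. Since $\langle X'\rangle^{(j-1)}\le N$, the pair $(X',U')$ has level $j-1$ and range $\ell'$.
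\end{proof}

\subsection{Elements with small determinant}

The gain in the next lemma has a simple source. By the pigeonhole principle, bringing one eigenvalue within $\beta$ of $1$ costs a factor $\beta$ in the number of elements. The representation is real, so the conjugate eigenvalue comes for free, and the determinant gains a factor $\beta^2$.

\begin{lemma}\label{gain}
Let $E\le\HH$ have dimension $m\le d$. Let $X$ be symmetric, with $C=\langle X\rangle$ tame and $a=\log|X|\ge\lambda^{21}/4$. Suppose that $\kappa_E\le K^{-9}$ on $X$, and that
\begin{equation}\label{discrete}
\|(g-1)P_E\|\ge d^{-21}\qquad\text{for all }1\ne g\in X^{D^4}.
\end{equation}
Then some $1\ne g\in X^{D^4}$ has $\LL_E(g)\ge3a/2$.
\end{lemma}

We first show that the eigenvalues which we do not control can be made harmless. Write $E_\C$ for the complexification of $E$.

\begin{claim}\label{average}
Let $Y$ be symmetric and generate a solvable group of order greater than $D$. Let $F\le E_\C$ satisfy $\|(y-1)P_F\|\le\beta$ for all $y\in Y$. Then some $1\ne g\in Y^D$ has
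\[
\LL_E(g)\ge-\dim F\cdot\log(\varepsilon+D\beta)-1 .
\]
\end{claim}

\begin{proof}
Each term of the derived series of $\langle Y\rangle$ is generated by at most $d$ elements of $Y^{\exp(O(\lambda^2))}$. Either one of these has order at least $d^2$, or $Y^{D/2}=\langle Y\rangle$. Using its powers in the first case and Fact \ref{facts}(e) in the second, we find a set $Z\subseteq Y^{D/2}$ of $d^2$ commuting elements.

Let $F'=E_\C\cap F^\perp$. For every integer $k$, commutativity gives
\[
\Ex_{z,z'\in Z}\tr\big(P_{F'}(z^{-1}z')^k\big)=\|\Ex_{z\in Z}\,z^kP_{F'}\|_2^2\ge0 .
\]
By \eqref{series}, the mean of $\LL_{F'}(z^{-1}z')$ is at least $-o(1)$. The pairs with $z=z'$ contribute at most $\lambda^{21}/d$. So some $g=z^{-1}z'\ne1$ has $\LL_{F'}(g)\ge-1$. Now apply \eqref{jensen} to $F$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gain}]
In each of two cases we shall choose a symmetric set $X_1\subseteq X^{D^2}$ generating a solvable group. Lemma \ref{LK} applies to $X_1$ and $E_\C$ with $\beta=K^{-8}$. Among the unit vectors admitting a partition as in that lemma, choose a basis $\xi_1,\dots,\xi_m$ of maximal volume. By the lemma and maximality, each $\xi_i$ is at distance at least $1/D$ from the span of the others. So an element which moves each of several $\xi_i$ by at most $\beta'$ moves the unit vectors in their span by at most $dD\beta'$.

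\emph{Case 1: $|C/\Sol(C)|\le e^{a/10}$.}
Take $X_1=X^2\cap\Sol(C)$, so that $|X_1|\ge e^{9a/10}$. Put $\varepsilon_1=\exp(-\lambda^{20})$. We construct sets $X_1=Y_0\supseteq Y_1\supseteq\cdots$ such that $Y_i^{-1}Y_i$ moves each of $\xi_1,\dots,\xi_i$ by at most $\varepsilon_1$.

Let $Y$ be the largest intersection of $Y_{i-1}$ with a class of the partition belonging to $\xi_i$. There are scalars $\theta(y)$ of modulus $1$ such that
\[
y^{-1}y'\xi_i=\theta(y)^{-1}\theta(y')\xi_i+O(K^{-7})\qquad(y,y'\in Y).
\]
Let $Y_i$ be a largest subset of $Y$ on which $\theta$ lies in an arc of length $\varepsilon_1/2$. Call $i$ \emph{cheap} if all the ratios $\theta(y)^{-1}\theta(y')$ on $Y$ are within $3\varepsilon_1$ of $\pm1$, and \emph{expensive} otherwise. Then $|Y_i|/|Y_{i-1}|$ is at least $D^{-2}$ in the cheap case, and at least $\varepsilon_1D^{-2}$ in the expensive case.

Stop at the first $j$ for which $|Y_j|\le e^{a/10}$ or $j=m$. Then $|Y_j|\ge e^{a/10}\varepsilon_1D^{-2}>D$. By \eqref{discrete} we cannot have $j=m$. So if $s$ of the indices are expensive, then
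\[
2j\lambda^7+s\lambda^{20}\ge4a/5 .
\]

For an expensive $i$, some element of $Y_{i-1}^{-1}Y_{i-1}$ has approximate eigenvalues $\theta$ and $\bar\theta$ on $\xi_i$ and $\bar\xi_i$, with $|\theta\pm1|>3\varepsilon_1$. On all earlier basis vectors and their conjugates it has approximate eigenvalues within $\varepsilon_1$ of $1$. All errors here are $O(K^{-7})$. Hence the $2s$ vectors $\xi_i,\bar\xi_i$, for $i$ expensive, are orthonormal up to $O(K^{-7}/\varepsilon_1)$.

Consequently there is a subspace $F$ of dimension $f=\max(j,2s)$ whose unit vectors are moved by at most $dD\varepsilon_1$ under $Y_j^{-1}Y_j$. The last display gives $f\lambda^{20}\ge(8/5-o(1))a$. Claim \ref{average} now yields $1\ne g\in X^{4D}$ with
\[
\LL_E(g)\ge f(\lambda^{20}-3\lambda^7)-1\ge3a/2 .
\]

\emph{Case 2: $|C/\Sol(C)|>e^{a/10}$.}
Each simple factor of the socle of $C/\Sol(C)$ contains a minimal non-abelian subgroup, which is solvable. A factor of order greater than $\exp(\lambda^3)$ is some $\mathrm A_k$, and contains $\mathrm A_4^{\lfloor k/4\rfloor}$. The group $C/\Sol(C)$ embeds in the automorphism group of its socle. So the socle contains a direct product $W$ of $n\ge a/\lambda^4$ non-abelian solvable groups, each of order at most $\exp(\lambda^3)$.

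Let $X_1$ be the set of elements of $X^{D^2}$ whose image lies in $W$. It maps onto $W$ by Proposition \ref{propC}(i), which applies with $L=D$ by Fact \ref{facts}(a),(b). Put $j=\min(m,\lfloor a/\lambda^{12}\rfloor)$. Some class $Y$ of the common refinement of the partitions for $\xi_1,\dots,\xi_j$ has an image of density at least $D^{-j}$ in $W$. So the image $W_0$ of $\langle Y^{-1}Y\rangle$ has index at most $D^j$.

We claim that $|W_0'|>D$. Otherwise $W_0'$ projects injectively to some set of at most $2\lambda^7$ coordinates. The kernel of this projection on $W_0$ is then abelian, and its index in $W$ is at most $\exp(a/\lambda^5+2\lambda^{10})<2^n$. This is impossible, since an abelian subgroup of $W$ has a proper image in every coordinate.

Thus $\langle Y^{-1}Y\rangle'$ has order greater than $D$. By Lemma \ref{basic}(i) it is generated by a symmetric set of conjugates of commutators, of length at most $3d$ in $Y^{-1}Y$. These move each of $\xi_1,\dots,\xi_j$ by $O(dK^{-7})$. By \eqref{discrete} we have $j<m$. Claim \ref{average} gives $1\ne g\in X^{D^4}$ with $\LL_E(g)\ge j(\lambda^{21}-1)-1\ge3a/2$.
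\end{proof}

\subsection{Proof of Proposition \ref{propA}}

Suppose that $S^Q\ne G$. Take the $N$-chart $(x,E)$ of Proposition \ref{chart}, and let $g_0$ be the element in part (ii). Put $\rho_j=\varepsilon^{-3j}$, so that $\rho_j\le K^{1/3}$ for $j\le5\lambda$. In this range we construct elements
\[
1\ne g_j\in B_x(\rho_j)\qquad\text{with}\qquad\LL_E(g_j)\ge(4/3)^j\LL_E(g_0).
\]

Given $g_j$, put $X=C_G(g_j)\cap B_x(\rho_j/\varepsilon^2)$. Both $g_j$ and $X$ lie in $S^Q$, so $\langle X\rangle$ is tame by hypothesis. Lemma \ref{count} gives
\[
\log|X|\ge\LL_E(g_j)-\log N-O(1)\ge\tfrac9{10}\LL_E(g_j)\ge\lambda^{21}/4 .
\]
Since $X^{D^4}\subseteq B_x(\rho_{j+1})$, the remaining hypotheses of Lemma \ref{gain} follow from flatness and Proposition \ref{chart}(i). That lemma provides $g_{j+1}$, as $\frac32\cdot\frac9{10}>\frac43$.

For $j=\lceil4\lambda\rceil$ we obtain $\LL_E(g_j)>d\lambda^{21}$. This is impossible, because $\dim E\le d$. The proofs of Proposition \ref{propA} and of Theorem \ref{main} are complete.

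\section{A bound for linear groups}\label{sec:linear}

We now prove Theorem \ref{linear}. For a finite group $G$, let $\epsilon(G)$ be the largest exponent of $N/N'$ over the normal subgroups $N$ of $G$. Let $T$ run over the non-abelian composition factors of $G$, and let $\mu(T)$ be the least degree of a faithful permutation representation of $T$. Put
\[
h=\max\{1,\ \diam(T)\},\qquad\theta=\max\Big\{1,\ \frac{\log\diam(T)}{\log\mu(T)}\Big\},
\]
with the maxima taken over all such $T$. Theorem 1.1 of \cite{EMST} states that
\[
\diam(G)=O\big(\epsilon(G)\,(\log|G|)^{31+5\theta}\,h\big).
\]

A finite abelian group has an element whose order is its exponent, so $\epsilon(G)\le e$. Theorem \ref{main} gives $\log h=O((\log\log|G|)^{100})$. Since $|T|\le\mu(T)!$, we have $\log\mu(T)\ge\frac12\log\log|T|$, so it also gives $\theta=O((\log\log|G|)^{99})$. The first assertion of Theorem \ref{linear} follows.

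Finally let $G\le\GL(V)$, where $V=\F_q^n$. For $g\in G$ the algebra $\F_q[g]$ has at most $|V|$ elements, so $g$ has order less than $|V|$. Also $\log|G|=O((\log|V|)^2)$. Therefore, for $|V|$ large,
\[
\diam(G)\le|V|\exp\big(O((\log\log|V|)^{100})\big)=|V|^{1+o(1)} .
\]

\end{document}
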